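\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Lnh}{\Lambda_{\rm nh}}
\newcommand{\cN}{\mathcal{N}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}

\title[Dirichlet and Garnett points]{The dimension of the set of Dirichlet and Garnett points of a finitely generated Kleinian group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the geodesic rays that leave a hyperbolic 3-manifold as quickly as possible, up to a bounded error. When the fundamental group is finitely generated, the limit points at which these rays end form a set of Hausdorff dimension at most one, and every value between zero and one occurs. Horospheres that are not dense consequently have closures of dimension at most four, and every value in $(3,4]$ occurs. For flute surfaces with bounded dividing loops the sharp bound on the set of endpoints is one half.
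\end{abstract}
\subjclass{30F40, 30F35, 37D40, 57K32}
\keywords{Critical ray, Garnett point, horosphere, degenerate end}
\maketitle

\section{Introduction}

A geodesic ray in a hyperbolic manifold $M=\HH^n/\Gamma$ is \emph{critical} if it realizes the distance between any two of its points, and \emph{subcritical} if it fails to do so by a bounded amount. The limit points of $\Gamma$ at which such rays end make up the \emph{non-horospherical limit set} $\Lnh$. It consists of the Dirichlet points, which lie on the boundary of a tile of the Dirichlet tessellation, and the Garnett points \cite{Sullivan,NW,Haas}. It is also the set of limit points at which horospheres fail to be dense \cite{Eberlein,DalBo}. Our concern is with its size.

For a geometrically finite group $\Lnh$ is countable. For an infinitely generated group it can be large: Haas and Susskind \cite{HS} realized an arbitrary compact subset of $\RR$, up to isolated points, as the boundary at infinity of a Dirichlet polygon for a flute surface. Between these extremes lie the finitely generated Kleinian groups with degenerate ends. Sullivan \cite{Sullivan} proved that for these $\Lnh$ has area zero. On the other hand, the limit set has Hausdorff dimension two \cite{BJ}, and so does the non-conical limit set \cite{MY}. When the injectivity radius is bounded below, even the rays that escape at a linear rate have dimension two \cite{Gonye}. Farre, Landesberg and Minsky \cite{FLM1} showed that $\dim\Lnh=0$ for infinite cyclic covers of closed surfaces. Critical and subcritical rays in degenerate ends were studied by Lecuire and Mj \cite{LM}; see also the discussion of that paper in \cite{FLM1}. We know of no earlier bound below two that holds for all finitely generated Kleinian groups. We determine all the possible dimensions.

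\begin{thm}\label{main}
If $\Gamma$ is a finitely generated Kleinian group, then $\dim\Lnh\le 1$. If moreover the injectivity radius of $\HH^3/\Gamma$ is bounded below, then $\dim\Lnh=0$. For every $s\in[0,1]$ there is a Kleinian group, isomorphic to the fundamental group of the closed surface of genus two and with limit set the whole sphere, for which $\dim\Lnh=s$.
\end{thm}

The upper bounds hold for the larger class of rays that escape with asymptotic speed one. In the examples the Dirichlet points have dimension zero, so the dimension is carried by the Garnett points.

Regard a horosphere, with its inward normals, as a subset of the five-dimensional unit tangent bundle $T^1M$. Let $\mathcal E\subset T^1M$ be the set of vectors that point at the limit set.

\begin{thm}\label{horo}
Let $M$ be a hyperbolic 3-manifold with finitely generated fundamental group. A horosphere centered at a limit point is either dense in $\mathcal E$ or has a closure of Hausdorff dimension at most $4$. Every number in $(3,4]$ is the dimension of a horosphere closure in some such $M$ with $\mathcal E=T^1M$.
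\end{thm}

By comparison, horocycle closures in infinite cyclic covers of closed surfaces have integer dimension \cite{FLM2}, and the examples of fractional dimension in \cite{DFLM} have infinitely generated groups. The same methods apply to the surfaces of \cite{Haas,HS}.

\begin{thm}\label{flute}
Suppose that the dividing loops of a flute surface, and the closed geodesics around its holes, have bounded length. Then $\dim\Lnh\le\frac12$. Equality holds if the $k$th dividing loop has length $2^{-k}$ and consecutive loops are separated by a puncture.
\end{thm}

Our approach is to count separately the choices that a ray can make in the thick part and in the thin part of $M$. In the thick part, exponentially many choices would produce three distinct pasts and three distinct futures, each past joined to each future with almost no loss of distance. A rank computation shows that this cannot happen. In the thin part the number of choices grows at only half the usual rate. For the examples we build a chain of long Margulis tubes in which nearly all of those choices are available.

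Section \ref{basic} collects definitions and two elementary lemmas. In Section \ref{gluing} we build manifolds from ideal octahedra, and in Section \ref{special} we find a large family of subcritical rays in them. Sections \ref{growth} and \ref{counting} contain the estimates for the thick part. Theorems \ref{main} and \ref{flute} are proved in Section \ref{bound}, and Theorem \ref{horo} in Section \ref{closures}.

\section{Basic properties of rays and thin parts}\label{basic}

Throughout, $n$ is $2$ or $3$, and $\Gamma$ is a non-elementary, torsion-free, discrete group of orientation preserving isometries of $\HH^n$. Its limit set is $\Lambda$, and $X$ is the convex core of $M=\HH^n/\Gamma$. Fix $\mu>0$ less than half the Margulis constant. A point of $M$ is \emph{thin} if an essential loop of length less than $\mu$ passes through it, and \emph{thick} otherwise. The letter $C$ denotes constants, which may depend on $M$ and $\mu$ and may change from line to line.

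Choose a thick point $p\in X$ and a lift $o\in\HH^n$. For $\xi\in\Lambda$ let $\tilde\sigma_\xi$ be the ray from $o$ to $\xi$. Its projection $\sigma_\xi$ lies in $X$. Paths are parameterized by arc length. For a path $c$ starting at $p$, the function
\[
\Delta_c(t)=t-d(p,c(t))
\]
is nondecreasing. A ray is critical if this function vanishes, and subcritical if it is bounded and nonzero. The balls $B(\tilde\sigma_\xi(t),t-C)$ increase to a horoball, so $\Delta_{\sigma_\xi}$ is bounded exactly when some horoball at $\xi$ misses $\Gamma o$. The set $\Lnh$ of such $\xi\in\Lambda$ therefore does not depend on $o$, and is unchanged on passing to a subgroup of finite index. A point of $\Lnh$ is a \emph{Dirichlet point} if one of its $\Gamma$-translates is the endpoint of a critical ray from $o$, and a \emph{Garnett point} otherwise.

An \emph{excursion} of a ray $\sigma$ is a maximal interval of time during which it is thin. The \emph{thin proportion} of $\sigma$ is
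\[
\theta(\sigma)=\lim_{D\to\infty}\liminf_{T\to\infty}\frac1T\,
\bigl|\{t\le T: t\text{ is in an excursion longer than }D\}\bigr|.
\]

We use the following standard facts without comment. A ball of radius $R$ can be covered by $Ce^{2R}$ unit balls. If two geodesic segments have endpoints a bounded distance apart, then a point of one at distance at least $r$ from its ends is within $Ce^{-r}$ of the other. Two rays from a point are a bounded distance apart at time $t$ exactly when their angle is $O(e^{-t})$.

\begin{lemma}\label{thin}
Let $H$ be a component of the preimage of the thin part, and let $x\in\partial H$.
\begin{enumerate}
\item[(a)] If $n=3$, the distance from $x$ to $z\in\partial H$ in the flat metric of $\partial H$ is at most $\pi\sinh(d(x,z)/2)$.
\item[(b)] The set $\partial H\cap B(x,\ell)$ can be covered by $Ce^{(n-1)\ell/2}$ unit balls.
\item[(c)] A unit ball meets at most $C$ such components.
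\item[(d)] If $z$ projects to within $D$ of a thick point, then a ball of radius $3$ contains at most $Ce^{2D}$ points of $\Gamma z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n=3$, and write $d$ and $\rho$ for the hyperbolic and flat distances from $x$ to $z$. If $H$ is a horoball then $\rho=2\sinh(d/2)$. Otherwise $H$ is the $r$-neighborhood of a geodesic. If the cylindrical coordinates of the two points differ by $u$ along the axis and by an angle $|\phi|\le\pi$, then
\[
2\sinh^2(d/2)=\cosh^2r\,(\cosh u-1)+\sinh^2r\,(1-\cos\phi)\ge 2\rho^2/\pi^2 .
\]
This gives (a), and (b) follows. When $n=2$ the same formulas, with $\phi\in\{0,\pi\}$, show that the set in (b) lies in two arcs of length $Ce^{\ell/2}$.

Balls of radius $\mu/2$ about points of distinct components are disjoint by the Margulis lemma, which gives (c). For (d), compare $\Gamma z$ with the orbit of the thick point, which is $\mu$-separated.
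\end{proof}

All our lower bounds come from the next lemma.

\begin{lemma}\label{tree}
Let $t_k$ be an increasing sequence with $t_k/k\to\infty$ and $t_{k+1}/t_k\to1$, and let $n_k$ be positive integers with $t_k^{-1}\sum_{j\le k}\log n_j\to s$. Suppose that for each $\omega\in\prod_k\{1,\dots,n_k\}$ we have a path $c_\omega:[0,\infty)\to X$ starting at $p$, and that the following hold with uniform constants.
\begin{enumerate}
\item[(a)] $\Delta_{c_\omega}$ is bounded.
\item[(b)] At a time $t_k+O(1)$, the lift of $c_\omega$ from $o$ passes through a point $x(\omega_1,\dots,\omega_k)$ that depends only on the indicated coordinates.
\item[(c)] For fixed $\omega_1,\dots,\omega_{k-1}$, these $n_k$ points are a definite distance apart.
\end{enumerate}
Then each lift stays a uniformly bounded distance from a critical or subcritical ray, and the endpoints form a compact set $K\subset\Lnh$ with $\dim K\ge s$.
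\end{lemma}

\begin{proof}
By (a), the lift $\tilde c_\omega$ satisfies $d(\tilde c_\omega(t),\tilde c_\omega(t'))\ge|t-t'|-C$. By the stability of quasigeodesics it converges to a point $\xi(\omega)\in\Lambda$, and $d(\tilde c_\omega(t),\tilde\sigma_{\xi(\omega)}(t))\le C$. Thus $\xi(\omega)\in\Lnh$. By (b), $\xi(\omega)$ is continuous in $\omega$.

Let $\nu$ be the image of the uniform product measure. Suppose that $\xi(\omega)$ is within $e^{-t_k}$ of a given point $\xi$, as seen from $o$. Then for every $j\le k$ the point $x(\omega_1,\dots,\omega_j)$ is a bounded distance from $\tilde\sigma_\xi(t_j)$. By (c) this leaves at most $C$ values of $\omega_j$ once the earlier coordinates are known. Hence
\[
\nu\bigl(B(\xi,e^{-t_k})\bigr)\le C^k/(n_1\cdots n_k)=e^{-(s+o(1))t_{k+1}},
\]
and the mass distribution principle applies.
\end{proof}

\section{Gluing octahedra}\label{gluing}

We first build a manifold with infinitely many cusps whose geometry is known exactly. We then fill the cusps, disturbing that geometry as little as we please.

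\subsection{The blocks}

The construction in this subsection is Agol's \cite[Section 2]{Agol1}. Color the faces of a regular ideal octahedron like a checkerboard, and double it along the dark faces. The result is a hyperbolic manifold $O$, which we call a \emph{block}. It is bounded by four totally geodesic thrice punctured spheres, and it has six cusps, one for each pair of these spheres. Call two of the spheres the bottom and the other two the top. Then $O$ has a lower cusp, an upper cusp, and four vertical cusps that run from bottom to top. Topologically, $O$ is the region between two pants decompositions of a four-holed sphere whose curves meet twice.

Let $\Sigma$ be the closed surface of genus two, cut into two pairs of pants by three nonseparating curves labeled $1,2,3$. Take a bi-infinite word in these letters in which each letter occurs infinitely often in both directions. Read the letter $i$ as the instruction to replace the curve labeled $i$ by a nonseparating curve that meets it twice and misses the other two. The $m$th letter gives a block $O_m$, and we glue the top of $O_m$ to the bottom of $O_{m+1}$ by the isometries that the pants prescribe. Because of the symmetries of $O$, a stack of consecutive blocks depends, up to isometry, only on the subword that spells it.

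The union $N$ of the blocks is a complete hyperbolic manifold. It is homeomorphic to $\Sigma\times\RR$ with a locally finite family of level curves removed, one for each curve that is created. If a curve is created by the $m$th letter and destroyed by the $m'$th, then its cusp is made of the upper cusp of $O_m$, two vertical cusps of each block in between, and the lower cusp of $O_{m'}$.

The horoballs that cut unit squares from the corners of the octahedron have disjoint interiors, and they are tangent along each edge. Shrink each of them by the distance $\log2$. The boundaries of the resulting cusp neighborhoods in $O$ are flat annuli of circumference $1$ and width $\frac12$, and these match up in $N$. From now on a \emph{cusp} $T$ of $N$ means one of these closed neighborhoods. Its boundary is a flat torus, and the core of any of its annuli is its \emph{longitude}. Distinct cusps are at least $\log 4$ apart. Two cusps that meet the same thrice punctured sphere are joined in it by an arc of length exactly $\log4$. Let $N_0$ be the complement of the interiors of the cusps.

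Choose a locally Lipschitz \emph{height function} $y:N\to\RR$, the same on every block up to an additive constant, that increases by $\frac12$ from the bottom of a block to its top. We take it to be constant on the bottom, on the top, and on the lower and upper cusps. On a vertical cusp we take it to be the Euclidean coordinate across the annulus. It is Lipschitz on any bounded neighborhood of $N_0$. A geodesic arc of length $\ell$ in a cusp $T$, with endpoints on $\partial T$, lies above a flat geodesic of length $2\sinh(\ell/2)$. Therefore
\begin{equation}\label{variation}
\text{the variation of $y$ along such an arc is at most }2\sinh(\ell/2).
\end{equation}

\subsection{Filling the cusps}

Infinite sequences of fillings of the following kind go back to Thurston \cite{Th2} and to Bonahon and Otal \cite{BO}. They are also used for the examples in \cite{LM}. We need the distortion to decay at a prescribed rate.

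\begin{prop}\label{fill}
For each cusp $T$ let $R_T\ge1$ be given, and for each $m$ let $0<\eta_m\le1$ be given. Form $N'$ by deleting from each $T$ the points farther than $R_T$ from $N_0$. Then there are a complete hyperbolic manifold $M$ homeomorphic to $\Sigma\times\RR$ and an embedding $\Phi:N'\to M$ with the following properties. Lengths of paths in $O'_m=O_m\cap N'$ are changed by a factor of at most $1+\eta_m$. The complement of $\Phi(N')$ consists of one solid torus for each cusp. The longitudes are essential in $M$.
\end{prop}

\begin{proof}
We define finite volume manifolds $W_m$, each bounded by four totally geodesic thrice punctured spheres, together with compact sets $K_m\subset W_m$. Start with $W_0=O_0$ and $K_0=O_0'$. A thrice punctured sphere has only one hyperbolic structure, so without changing any metric we may form
\[
W_m^+=O_{-m}\cup W_{m-1}\cup O_m,\qquad K_m^+=O'_{-m}\cup K_{m-1}\cup O'_m .
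\]
The manifold $W_m^+$ has at most two torus cusps. Fill each along a slope that meets the longitude once, and call the result $W_m$.

Apply Thurston's Dehn filling theorem \cite{Th1} to the double of $W_m^+$, filling symmetrically. If the slopes are long, the double of $W_m$ is hyperbolic, and its reflection is an isometry by Mostow--Prasad rigidity. Thus $W_m$ is hyperbolic with totally geodesic boundary. It converges geometrically to $W_m^+$ as the slopes lengthen, so there is an embedding $\varphi_m:K_m^+\to W_m$ as close to an isometry as we wish in the $C^\infty$ topology. After a small correction in a collar, $\varphi_m$ agrees on $K_m^+\cap\partial W_m^+$ with the isometry from $\partial W_m^+$ to $\partial W_m$. Let $K_m$ be the union of $\varphi_m(K_m^+)$ and the new solid tori. It meets $\partial W_m$ in the correctly truncated spheres, and the induction continues.

Let $M$ be the direct limit of the $K_m$. If the $\varphi_m$ approach isometries fast enough, the metrics converge smoothly on compact sets to a hyperbolic metric on $M$. The piece $O'_m$ is attached isometrically at step $|m|$ and is distorted only by the $\varphi_j$ with $j\ge|m|$. So we can keep its total distortion below $1+\eta_m$. This defines $\Phi$.

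A divergent path in $M$ either eventually stays in $\Phi(N')$, or crosses infinitely many of the collars $\Phi(T\cap N')$. In both cases it has infinite length, so $M$ is complete. Finally, filling a level curve along a slope that meets the longitude once amounts to cutting $\Sigma\times\RR$ along a level and regluing by a power of a Dehn twist. Hence $M$ is homeomorphic to $\Sigma\times\RR$, and each longitude is an essential curve in a level.
\end{proof}

\section{A special class of subcritical rays}\label{special}

\begin{prop}\label{example}
Let $0<s\le1$. There is a hyperbolic manifold $M$ homeomorphic to $\Sigma\times\RR$, with limit set the whole sphere, such that the following hold for suitable $\mu$ and $p$.
\begin{enumerate}
\item[(a)] $\Lnh$ contains a compact set $K$ with $\dim K\ge s$.
\item[(b)] If $\sigma$ is a critical or subcritical ray from $p$, then $\theta(\sigma)\le s$, and the distance from $\sigma(t)$ to the thick part is $o(t)$.
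\end{enumerate}
\end{prop}

The rays in (a) pass through a chain of tubes. In each tube they choose how often to wind, as the subcritical rays of \cite{Haas} do in collars. They also choose where to cross over to the next tube.

Put $e_k=\lceil 2^k/k^2\rceil$, and build $N$ from the word
\[
\cdots123\,123\,A_1J_1A_2J_2A_3J_3\cdots .
\]
Here $A_k=(23)^{2^k}$ for odd $k$, and $A_k=(13)^{2^k}$ for even $k$. If $k$ is not a square then $J_k=(3)^{e_k}$. If $k$ is a square then $J_k=(123)^{r_k}$, where $r_k\ge3$ is chosen below. We use the same names for the corresponding stacks of blocks. The stack $A_k$ has height $2^k$.

The curve whose label is missing from $A_k$ gives a cusp $T_k$ that runs through all of $A_k$. We call these cusps \emph{long}. If $k$ is not a square, then $T_k$ and $T_{k+1}$ both run through all of $J_k$, and each reaches at most two blocks beyond it. If $k$ is a square, each reaches at most three blocks into $J_k$. Every other cusp meets a bounded number of blocks, and we call it \emph{short}. A shortest arc with endpoints in $N_0$ enters a short cusp only to a bounded depth. So, outside the long cusps, $y$ changes along such an arc by at most $C$ times its length.

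Let $w_k=d(T_k,T_{k+1})$. We select some arcs of length $w_k$ from $T_k$ to $T_{k+1}$ and call them \emph{bridges}. If $k$ is not a square then $w_k=\log4$, and we take $e_k$ bridges, one in the top of each block of $J_k$.

Suppose that $k$ is a square. Let $\rho(r)$ be the distance, in the stack $(123)^r$, between the parts of its bottom and top that lie outside the cusps. Then $\rho(r+1)\le\rho(r)+C$ and $\rho(r)\ge r/C$. So we can choose $r_k=O(k^{3/2})$ with
\[
\rho(r_k)=4(s^{-1}-1)k^{3/2}\log2+O(1).
\]
A shortest arc from $T_k$ to $T_{k+1}$ crosses all but six blocks of $J_k$, and these two cusps meet the bottom and top of $J_k$ respectively. Hence $w_k=\rho(r_k)+O(1)$. We take one shortest arc as the only bridge. For large $k$ it is too short to reach another long cusp, so the heights of its endpoints are within $O(k^{3/2})$ of those of $J_k$.

With these choices,
\begin{equation}\label{tk}
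t_k:=\sum_{j\le k}2j\log2+\sum_{j<k}w_j=s^{-1}k^2\log2+O(k^{3/2}).
\end{equation}
Fix a point $p\in\partial T_1$.

\begin{lemma}\label{distance}
If $z\in N_0$ lies at or above the top of $A_k$, then $d_N(p,z)\ge t_k-C$.
\end{lemma}

\begin{proof}
Let $c$ be a shortest arc from $p$ to $z$. Let $Z_j$ be $A_j$ with three blocks removed from each end. The sets $Z_j\cup T_j$ are pairwise disjoint. For $3\le j\le k$, take the subarc of $c$ that ends on first reaching the top of $Z_j$ and begins at the last previous visit to its bottom. If an endpoint lies inside $T_j$, prolong the subarc until it reaches $\partial T_j$. This gives disjoint subarcs $c_j\subset Z_j\cup T_j$, which occur in order along $c$.

Every point of $c_j$ outside $T_j$ is a bounded distance from $\partial T_j$, which has diameter $O(j)$ in $N$. Since $c$ is shortest, the part of $c_j$ outside $T_j$ has length $O(j)$, and $y$ varies by $O(j)$ along it. Let $\ell_j$ be the length of the part inside $T_j$. By (\ref{variation}) and the superadditivity of $\sinh$,
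\[
e^{\ell_j/2}\ge2\sinh(\ell_j/2)\ge2^j-O(j).
\]
For large $j$, therefore, $c_j$ meets $T_j$ and $\ell_j\ge 2j\log2-O(j2^{-j})$. Between the last point of $c_j$ in $T_j$ and the first point of $c_{j+1}$ in $T_{j+1}$, the arc $c$ has length at least $w_j$. Adding these lengths proves the lemma.
\end{proof}

We now describe the paths. In the upper half-space $\CC\times(0,\infty)$, lift $T_k$ to the horoball above height $1$. Arrange that the longitude is $z\mapsto z+i$, and that one of the two strips of $\partial T_k$ running through $A_k$ lifts to $0\le\operatorname{Re}z\le2^k$, with its bottom on the left. The cusp extends only $O(2^k/k^2)$ above and below $A_k$. So the endpoint of each bridge arriving at $T_k$ has a lift $z$ within $O(2^k/k^2)$ of $0$. Likewise the initial point of each departing bridge has a lift $z'$ within $O(2^k/k^2)$ of $2^k$. Fix these lifts, treating $p$ as the point of arrival at $T_1$.

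Having arrived at $z$, a path makes its $k$th choice $\omega_k$. This consists of a departing bridge and an integer $0\le j<e_k$. The path follows the geodesic from $z$ to $z'+ij$, and then crosses the bridge. The geodesic has length
\[
2\sinh^{-1}\bigl(|z'+ij-z|/2\bigr)=2k\log2+O(k^{-2}).
\]
The errors are summable, so the resulting path $c_\omega$ leaves $T_k$ at time $t_k+O(1)$. By Lemma \ref{distance}, applied when $k$ is not a square, the functions $\Delta_{c_\omega}$ are uniformly bounded. The number $n_k$ of choices is $e_k$ if $k$ is a square and $e_k^2$ otherwise. Thus
\begin{equation}\label{nk}
\sum_{j\le k}\log n_j=(1+o(1))\,k^2\log2 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{example}]
Take each $R_T$ to be at least ten times the flat diameter of $\partial T$, and large enough that all the $c_\omega$ lie in $N'$. Let $d_m$ be the intrinsic diameter of $O_m'$, and put $\eta_m=2^{-|m|}/(1+d_m)$. Apply Proposition \ref{fill}, and write $p$ also for $\Phi(p)$. Let $V_T$ be the solid torus bounded by $\Phi(\partial T)$.

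By the choice of $R_T$, shortest arcs between points of $N_0$ stay in $N'$, and shortest arcs between points of $\Phi(N_0)$ stay in $\Phi(N')$. Such an arc, or any subarc of a path $c_\omega$, spends a length at most $2d_m+C$ in the $m$th block. So its length changes by a bounded amount under $\Phi$ or $\Phi^{-1}$. In particular
\begin{equation}\label{compare}
d_M(\Phi(x),\Phi(z))=d_N(x,z)+O(1)\qquad(x,z\in N_0).
\end{equation}

Balls of a fixed small radius about points of $N_0$ are embedded in $N'$. We may therefore choose $\mu$ so that $\Phi(N_0)$ is thick. Every point of $\Phi(N_0)$ lies on an essential loop of bounded length, freely homotopic to a longitude, and the $V_T$ are compact and disjoint. Hence $M$ contains no half-space, and the limit set is the whole sphere.

We apply Lemma \ref{tree} to the paths $\Phi\circ c_\omega$, marking the points at which their lifts leave the successive solid tori $V_{T_k}$. Conditions (a) and (b) have been checked. For (c), distinct bridges begin a definite distance apart in $M$. Distinct windings with the same bridge give lifts of one thick point that differ by a nonzero power of a longitude, so these lifts are at least $\mu$ apart. Now (\ref{tk}) and (\ref{nk}) give part (a) of the proposition.

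Let $\sigma$ be a ray from $p$ with $\Delta_\sigma\le b$. The time between its first and last visits to $V_T$ is at most $b$ plus the diameter of $\partial V_T$ in $M$. This is bounded for short cusps, and by (\ref{compare}) it is at most $2k\log2+b+C$ for $T_k$. All sufficiently long excursions therefore take place in the $V_{T_k}$. By Lemma \ref{distance} and (\ref{compare}), $d(p,V_{T_j})\ge t_{j-2}-C$. So, for large $k$, the ray meets only those with $j\le k+3$ before time $t_k$. It spends a time at most $(1+o(1))k^2\log2$ in them, and stays within $O(k)$ of the thick part. Comparing with (\ref{tk}) gives (b).
\end{proof}

\section{The growth of the thick part}\label{growth}

We return to a general $M$. Call a path \emph{$D$-shallow} if each of its points is within $D$ of a thick point of $X$. Call $M$ \emph{narrow} if there is a number $\kappa$ with the following property. For all $q\in M$ and $D,L\ge1$, the terminal points of the $D$-shallow paths of length at most $L$ that start in $B(q,1)$ can be covered by $(Le^D)^\kappa$ unit balls.

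\begin{prop}\label{narrow}
A hyperbolic 3-manifold with finitely generated fundamental group is narrow.
\end{prop}

We use the tameness theorem of Agol \cite{Agol2} and Calegari and Gabai \cite{CG}, in the geometric form due to Bonahon \cite{Bonahon} and Canary \cite{Ca1,Ca2}. Let $M_0$ be the complement of the cuspidal components of the $\mu/2$-thin part. There are finitely many cusps, and $M_0$ has finitely many ends. Each end is either \emph{geometrically finite}, meaning that it has a neighborhood disjoint from $X$, or \emph{simply degenerate}. A simply degenerate end has a product neighborhood, and there are a surface $F$ of finite type and proper maps $f_i:F\to M$ that go out the end. They are properly homotopic to a level surface within that neighborhood, extended into the adjacent cusps. Each $f_i$ maps the faces of some triangulation of $F$ to totally geodesic triangles. The triangulation can be taken to have an ideal vertex at each puncture and just one other vertex \cite{Ca2}.

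The next lemma is a coarse version of the interpolation in Canary's filling theorem \cite{Ca2}. Sets of measure zero are ignored.

\begin{lemma}\label{sweep}
A simply degenerate end has a neighborhood $U$ with the following property. For every compact $Z\subset U$ there are polyhedral sets $\Omega_0,\dots,\Omega_l$, with $\Omega_0=\emptyset$ and $\Omega_l\supset Z$, such that
\[
\operatorname{area}(U\cap\partial\Omega_j)\le C,\qquad
\operatorname{vol}(\Omega_j\mathbin{\triangle}\Omega_{j+1})\le C .
\]
The constant does not depend on $Z$.
\end{lemma}

\begin{proof}
Take $U$ beyond $f_1(F)$. For large $i$, the homotopy from $f_1$ to $f_i$ has odd degree over $Z$. The map $f_1$ equivariantly assigns points of $\overline{\HH}{}^3$ to the lifts of the vertices of its triangulation. Any triangulation with the same vertices can be straightened using these points. Degenerate simplices are allowed, and count as zero.

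The triangulation of $f_1$ is joined to that of $f_i$ by a sequence of flips \cite{Hatcher}. Each flip changes the straightened surface, as a chain modulo $2$, by the boundary of one straight tetrahedron. After the flips, we move the finite vertex to its position under $f_i$. This changes the chain by the boundary of one prism for each face, and so by the boundaries of boundedly many straight tetrahedra.

We obtain a sequence of $l$ tetrahedra. The boundary of the sum of the first $j$ is $f_1$ plus a bounded number of straight triangles, and for $j=l$ it is $f_1+f_i$. Let $\Omega_j$ be the set covered an odd number of times by the first $j$. Straight triangles have bounded area and straight tetrahedra have bounded volume, which gives the two estimates.

The set $\Omega_l$ has the same boundary modulo $2$ as the set where the homotopy has odd degree. Both meet the connected, noncompact manifold $M_0$ in relatively compact sets. So they agree in $M_0$, and $\Omega_l\supset Z$.
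\end{proof}

We combine this with the fact, familiar from graph searching \cite{Parsons}, that a large binary tree cannot be swept by small cuts.

\begin{lemma}\label{graph}
Given $d$ and $w$, there is a number $m$ with the following property. Let $\mathcal T$ be a rooted tree of height at most $R$ and degree at most $d$. Suppose that some sequence of sets of vertices runs from the empty set to the set of all vertices, changing by at most $w$ vertices at each step, and that each set is joined to its complement by at most $w$ edges. Then $\mathcal T$ has at most $(2d(R+1))^m$ vertices.
\end{lemma}

\begin{proof}
Suppose $\mathcal T$ contains a subdivided complete binary tree of depth $m$, directed away from the root. The number of its $2^m$ leaves that lie in one of our sets is $0$ or $2^m$, plus one term $\pm2^j$, $0\le j\le m$, for each of its edges that is cut. So this number takes at most $2(2m+3)^w$ values. It goes from $0$ to $2^m$ in steps of size at most $w$. Hence $2^m\le2w(2m+3)^w$. Choose $m$ so that this fails.

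We show by induction on $m$ that a tree containing no such binary tree satisfies the stated bound. For $m=0$ the tree is empty. In general, the vertices below which there is a binary tree of depth $m-1$ form a path from the root, possibly empty. Removing this path leaves at most $d(R+1)$ trees to which the inductive hypothesis applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{narrow}]
Let $Y$ consist of the thick points of $X$, together with the flat geodesics that join two such points on the boundary of a component of the thin part. We claim that $Y$ misses a neighborhood of each geometrically finite end. Such an end has a neighborhood with compact frontier that misses $X$. Every tube meets $X$, so only finitely many tubes meet this neighborhood, and they are compact. The boundaries of the rank two cusps are compact. If an end of the cylinder bounding a rank one cusp goes out a geometrically finite end, then the points of $X$ on the cylinder avoid a half-cylinder, and so do the flat geodesics between them. This proves the claim.

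Let $r=\mu/20$. Form a graph whose vertices are a maximal $r$-separated subset of $Y$, with edges between vertices at distance at most $3r$. It has bounded degree. The balls $B(v,4r)$ about the vertices are embedded in $M_0$ and have bounded overlap. By the claim, all but finitely many of them lie in one of the neighborhoods $U$ of Lemma \ref{sweep}, which we take to be disjoint.

Consider a finite subtree all of whose balls lie in one $U$. Apply Lemma \ref{sweep} to the union of these balls, and let $P_j$ be the set of vertices $v$ for which $\Omega_j$ fills at least half of $B(v,r)$. If an edge joins $v\in P_j$ to a vertex outside $P_j$, then both $\Omega_j$ and its complement have definite volume in $B(v,4r)$. By the relative isoperimetric inequality, $\partial\Omega_j$ has definite area there. So the number of these edges is bounded. If $v\in P_j\mathbin{\triangle}P_{j+1}$, then either $\Omega_j\mathbin{\triangle}\Omega_{j+1}$ fills a quarter of $B(v,r)$, or $\Omega_j$ fills between one quarter and three quarters of it. So the number of these vertices is also bounded.

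Apply Lemma \ref{graph} to shortest path trees. It shows that, after finitely many vertices are deleted, every ball of radius $R\ge1$ in the graph has at most $CR^m$ vertices. The same then holds in the whole graph. Indeed, apart from the deleted vertices, a ball is covered by balls of the smaller graph about its center and about the neighbors of the deleted vertices.

Now take a $D$-shallow path of length at most $L$ starting in $B(q,1)$. Fix a thick point $q'\in X$ within $D+1$ of $q$. Following the path in unit steps gives a chain of at most $L+3$ thick points of $X$ that starts at $q'$ and ends within $D$ of the terminal point. Consecutive points are joined by geodesics in $X$ of length at most $2D+2$. Replace the thin portions of these geodesics by flat geodesics. By Lemma \ref{thin}(a) we obtain a path in $Y$ of length at most $CLe^D$. Its end is within $r$ of one of $C(Le^D)^m$ vertices determined by $q'$. So the terminal point lies in one of $C(Le^D)^me^{2D}$ unit balls.
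\end{proof}

\section{Counting efficient segments}\label{counting}

Assume that $M$ is narrow, and let $h(x)=d(x,\Gamma o)$. Given $D\ge1$ and $\eta>0$, call a geodesic segment $[x,z]\subset\HH^n$ \emph{efficient} if its projection is $D$-shallow and
\[
|h(z)-h(x)|\ge d(x,z)-\eta .
\]
Since $h$ is invariant and $1$-Lipschitz, this property passes to translates, reversals and subsegments. Let $\cN(L)=\cN_{D,\eta}(L)$ be the least positive integer such that, for every $x$, the far ends of the efficient segments of length $L$ starting in $B(x,1)$ can be covered by $\cN(L)$ unit balls. Then
\[
\cN(L+L')\le\cN(L)\cN(L'),\qquad \cN(L)\le Ce^{2L}.
\]
In this section constants do not depend on $D$ or $\eta$.

\begin{prop}\label{entropy}
For every $\delta>0$ there is a $Q\ge1$ such that, for all large $D$,
\[
\cN_{D,\eta}(L)\le e^{\delta L}\qquad\text{when } L=QD \text{ and } \eta=e^{-L}.
\]
\end{prop}

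It will be important that $Q$ does not depend on $D$. We begin with a lemma from hyperbolic geometry. It is stated in $\HH^3$ and so covers $\HH^2$ as well.

\begin{lemma}\label{nine}
For large $\lambda$, there is no configuration of a $1$-Lipschitz function $h$ and points $m,a_1,a_2,a_3,b_1,b_2,b_3$ of $\HH^3$ with the following properties.
\begin{enumerate}
\item[(a)] The unit vectors $u_i$ at $m$ that point to the $a_i$ are more than $e^{-\lambda}$ apart, and so are the unit vectors $v_j$ that point to the $b_j$.
\item[(b)] For all $i,j$ there is a segment of length $40\lambda$, with midpoint within $1$ of $m$, that starts within $2$ of $a_i$ and ends within $2$ of $b_j$. Along it $h$ increases by at least $40\lambda-e^{-10\lambda}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $r=10\lambda$. Let $a_i'$ and $b_j'$ be the points at distance $r$ from $m$ in the directions $u_i$ and $v_j$. They lie within $O(e^{-r})$ of the first and second halves of the segment in (b). Hence
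\[
d_{ij}:=d(a_i',b_j')=h(b_j')-h(a_i')+O(e^{-r}).
\]
By the law of cosines, $\cosh d_{ij}=1+(1-\langle u_i,v_j\rangle)\sinh^2r$. Since $d_{ij}\le2r$, it follows that
\[
G_{ij}:=1-\langle u_i,v_j\rangle=\frac{e^{-h(a_i')}\,e^{h(b_j')}}{2\sinh^2r}+O(e^{-r}).
\]
So the matrix $G$ is within $O(e^{-10\lambda})$ of a matrix of rank one.

On the other hand $G=UV^{t}$, where $U$ and $V$ are the $3\times4$ matrices with rows $(1,u_i)$ and $(1,-v_j)$. The product of the three singular values of $U$ is the volume spanned by its rows, which is at least twice the area of the triangle $u_1u_2u_3$. This triangle has sides longer than $e^{-\lambda}$ and circumradius at most $1$, so its area is at least $e^{-3\lambda}/4$. The two largest singular values have product at most $3$. Thus the least one is at least $\epsilon=e^{-3\lambda}/6$, and the same holds for $V$.

The image of $V^t$ and the orthogonal complement of the kernel of $U$ are three-dimensional subspaces of $\RR^4$, so they share a plane. For $x$ in the preimage of this plane under $V^t$,
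\[
|Gx|\ge\epsilon|V^tx|\ge\epsilon^2|x| .
\]
A matrix of rank one annihilates some such $x\ne0$. Hence $e^{-6\lambda}\le Ce^{-10\lambda}$, which fails for large $\lambda$.
\end{proof}

The next step uses the counting argument of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST}, in the way that Erd\H{o}s \cite{Erdos} used it for unit distances in space. The exponent it gives is slightly less than the trivial value $40$.

\begin{lemma}\label{gain}
If $\lambda$ is large and $\eta\le e^{-10\lambda}$, then
\[
\cN(40\lambda)\le(\lambda e^D)^C\,\cN(\lambda)^{359/9}.
\]
\end{lemma}

\begin{proof}
Write $\cN=\cN(\lambda)$, and fix $x$. Let $\mathcal S$ be a maximal family of efficient segments of length $40\lambda$ that start in $B(x,1)$ and have far ends more than $1$ apart. It suffices to bound $|\mathcal S|$.

Since $M$ is narrow, the midpoints project into $(20\lambda e^D)^\kappa$ unit balls. Pass to a subfamily $\mathcal S'$, with $|\mathcal S|\le(\lambda e^D)^C|\mathcal S'|$, for which they project into one ball, and along which $h$ always increases or always decreases. Move each $S\in\mathcal S'$ by an element $\gamma_S\in\Gamma$ so that all the midpoints lie in a single ball $B(m,1)\subset\HH^n$.

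Among the initial and terminal points of the translated segments, choose a maximal set $P$ with mutual distances greater than $2$. Each point of $P$ is the far end of an efficient segment of length $20\lambda$ starting in $B(m,1)$. Therefore $|P|\le\cN^{20}$.

Call two points of $P$ \emph{close} if their directions from $m$ differ by at most $e^{-\lambda}$. If $a'$ is close to $a$, then the segment ending at $a'$ passes, after time $\lambda$, within a bounded distance of a point determined by $a$. Its remaining length is $19\lambda$. So at most $C\cN^{19}$ points are close to $a$.

Let $E$ be the set of pairs $(a,b)\in P\times P$ such that some translated segment starts within $2$ of $a$ and ends within $2$ of $b$. Given $a$, Lemma \ref{thin}(d) leaves at most $Ce^{2D}$ possibilities for $\gamma_S$. Given $\gamma_S$ and $b$, there are at most $C$ possibilities for $S$. Hence $|\mathcal S|\le(\lambda e^D)^C|E|$.

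By two applications of H\"older's inequality, there are at least $|E|^9/|P|^{12}$ sextuples $(a_1,a_2,a_3,b_1,b_2,b_3)$ for which all nine pairs $(a_i,b_j)$ are in $E$. By Lemma \ref{nine}, applied to $h$ or to $-h$, each of them has two $a_i$ that are close or two $b_j$ that are close. So there are at most $C|P|^5\cN^{19}$ of them. We conclude that
\[
|E|^9\le C|P|^{17}\cN^{19}\le C\cN^{359}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{entropy}]
Put $\lambda_j=40^jD$ and $s_j=\lambda_j^{-1}\log\cN(\lambda_j)$. Then $s_0\le C$. As long as $\eta\le e^{-10\lambda_j}$, Lemma \ref{gain} gives
\[
s_{j+1}\le\tfrac{359}{360}\,s_j+C(j+1)40^{-j}.
\]
If $\eta=e^{-\lambda_J}$ this holds for all $j<J$, and so $s_J\le C(359/360)^J$. Choose $J$ to make this at most $\delta$, and take $Q=40^J$.
\end{proof}

\section{Bounding the dimension}\label{bound}

\subsection{Rays of speed one}

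\begin{thm}\label{upper}
Let $M=\HH^n/\Gamma$ be narrow, and let $0\le\theta\le1$.
\begin{enumerate}
\item[(a)] The points $\xi\in\Lambda$ with $\Delta_{\sigma_\xi}(t)=o(t)$ and $\theta(\sigma_\xi)\le\theta$ form a set of dimension at most $(n-1)\theta/2$.
\item[(b)] The points $\xi\in\Lambda$ for which $\sigma_\xi$ is critical, and $\sigma_\xi(t)$ is within $o(t)$ of the thick part of $X$, form a set of dimension zero.
\end{enumerate}
\end{thm}

The factor $(n-1)/2$ is familiar as the entropy carried by a cusp; compare \cite{EKP}.

\begin{proof}
Fix $0<\delta<1$, and take $Q$ from Proposition \ref{entropy}. For $\xi$ as in (b) and every large integer $D$, the initial segment of $\tilde\sigma_\xi$ of length $L=QD$ is efficient. So $\xi$ lies in one of $e^{\delta L}$ fixed sets of diameter $Ce^{-L}$. The dimension is thus at most $\delta$, which proves (b).

For (a), we discard the countably many $\xi$ whose rays are eventually thin. Fix an integer $m\ge Q/\delta$. For each remaining ray $\sigma$ and every sufficiently large $D_1$, there are arbitrarily large $T$ such that
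\begin{equation}\label{time}
\begin{gathered}
\sigma(T)\text{ is thick, and the excursions longer than }D_1\\
\text{occupy at most }(\theta+\delta)T\text{ of }[0,T].
\end{gathered}
\end{equation}
To make $\sigma(T)$ thick, move $T$ back to the start of its excursion. This either lowers the proportion or changes it by $o(1)$. Taking a countable union, it suffices to consider the rays for which one fixed large integer $D_1$ works.

Put $D_{i+1}=QD_i/\delta$. For each $T$ as in (\ref{time}) there is an $i\le m$ such that the excursions with lengths in $(D_i,D_{i+1}]$ occupy at most $T/m$ of $[0,T]$. Call these excursions \emph{medium}, and the longer ones \emph{long}. Set $D=D_i$, $L=QD$ and $\eta=e^{-L}$. There are at most $T/D_{i+1}=\delta T/L$ long excursions in $[0,T]$.

Let $J=\lfloor T/L\rfloor$, and divide $[0,JL]$ into intervals of length $L$. Call an interval \emph{deep} if it lies in a long excursion. Otherwise call it \emph{good} if the corresponding segment of $\tilde\sigma$ is efficient, and \emph{bad} if it is not. A bad interval is of one of three kinds.

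First, $\Delta_\sigma$ may increase by more than $\eta$ across it. For large $T$ there are at most $\delta T/L$ of these, because $\Delta_\sigma(T)=o(T)$. Second, it may meet a medium excursion. An excursion of length $\ell>D$ meets at most $3\ell/D$ intervals, so there are at most $3T/(mD)\le3\delta T/L$ of these. Third, it may contain an endpoint of a long excursion. In all, there are at most $6\delta T/L$ bad intervals.

Fix $i$, $J$ and the pattern of good, bad and deep intervals. We follow $\tilde\sigma$ forward, keeping a list of unit balls one of which contains its position. A good interval multiplies the length of the list by at most $e^{\delta L}$. A bad interval multiplies it by at most $Ce^{2L}\le e^{3L}$.

Consider a maximal run of deep intervals, of total length $\ell$. It lies in one long excursion, and it begins and ends within $L$ of the ends of that excursion. Given a unit ball containing its initial point, Lemma \ref{thin}(c) leaves at most $C$ choices for the component $H$. For each, fix a point of $\partial H$ within $L+1$ of the center of the ball. The ray leaves $H$ within $\ell+2L+2$ of that point. By Lemma \ref{thin}(b), the run multiplies the length of the list by at most
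\[
Ce^{(n-1)(\ell+2L)/2}\,e^{2L}\le e^{5L}e^{(n-1)\ell/2}.
\]
There are at most $\delta T/L$ runs, and their total length is at most $(\theta+\delta)T$.

There are at most $3^J\le e^{\delta T}$ patterns, and $T<(J+1)L$. Put $a=(n-1)\theta/2$. Multiplying the estimates, we find that $\tilde\sigma(JL)$ lies in one of at most
\[
\exp\bigl((a+26\delta)(J+1)L\bigr)
\]
unit balls, which depend only on $i$ and $J$. Each ball confines $\xi$ to a set of diameter $Ce^{-JL}$. Every $\xi$ under consideration is covered in this way for infinitely many pairs $(i,J)$. The $(a+27\delta)$th powers of all these diameters have a finite sum. So the dimension is at most $a+27\delta$, and (a) follows.
\end{proof}

\subsection{The proof of Theorem \ref{main}}

For the upper bounds we may assume that $\Gamma$ is non-elementary and, by Selberg's lemma, torsion-free. Then $M$ is narrow by Proposition \ref{narrow}, and Theorem \ref{upper}(a) with $\theta=1$ gives $\dim\Lnh\le1$. If the injectivity radius is bounded below, choose $\mu$ so that there is no thin part, and take $\theta=0$.

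The value $s=0$ is thus attained by the fiber group of a closed hyperbolic 3-manifold that fibers over the circle with fiber $\Sigma$ \cite{Th2}. For $0<s\le1$, take the manifold of Proposition \ref{example}. Part (a) of that proposition gives $\dim\Lnh\ge s$. Part (b), with Theorem \ref{upper}(a), gives $\dim\Lnh\le s$. \hfill$\Box$

\medskip

By Theorem \ref{upper}(b), the Dirichlet points in these examples have dimension zero. We have not determined whether the Dirichlet points of a finitely generated Kleinian group can have positive dimension.

\subsection{The proof of Theorem \ref{flute}}

The convex core of the flute is a chain of pairs of pants with bounded boundary lengths. By comparing areas, the thick points of each pair of pants can be covered by a bounded number of unit balls. By the Collar Lemma, a ball of radius $L+D+1$ meets $O(L+D)$ of the pants. The terminal points in the definition of narrowness therefore lie in $C(L+D)e^{2D}$ unit balls. So the flute is narrow, and Theorem \ref{upper}(a) gives the bound $\frac12$.

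Now suppose that the dividing loop $\alpha_k$ has length $2^{-k}$, and that consecutive loops are separated by a puncture. The shortest arc from $\alpha_k$ to $\alpha_{k+1}$ has length $2k\log2+O(1)$. Mark a thick point on each of these arcs, and let $p$ be the first marked point. Consider the paths that follow the arcs in turn, running along $\alpha_k$ from one arc to the next with $j$ extra turns, where $0\le j<e_k$.

The total length spent on the loops is at most $\sum2^{-k}e_k<\infty$. Since every $\alpha_k$ separates the surface, the functions $\Delta$ of these paths are uniformly bounded. Different values of $j$ lead to different lifts of the next marked point. So Lemma \ref{tree} applies, with $n_k=e_k$ and $t_k\sim k^2\log2$. It gives $\dim\Lnh\ge\frac12$. \hfill$\Box$

\section{Horospheres that are not dense}\label{closures}

Let $b_\xi$ be the Busemann function at $\xi$ with $b_\xi(\tilde\sigma_\xi(t))=-t$. The horospheres in $\HH^3$ are the zero sets of the functions $b_\xi+c$, and they form a copy of $S^2\times\RR$. The unit tangent bundle of $\HH^3$ is a smooth plane bundle over this space. So the horosphere $\{b=0\}$ projects to a subset of $T^1M$ whose closure has dimension $2+\dim\overline{\Gamma b}$.

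The next lemma shows that $\overline{\Gamma b}$ can be as large as Theorem \ref{main} allows. Winding around short geodesics was used by Bellis \cite{Bellis} to enlarge horocycle closures, and the loss of distance computed below is the slack of \cite{FLM2}.

\begin{lemma}\label{closure}
Let $M$ and $K$ be as constructed in Section \ref{special}. There is a constant $C$ such that, for all $\xi,\xi'\in K$ and $c\ge C$, the function $b_{\xi'}+c$ is in the closure of $\Gamma b_\xi$.
\end{lemma}

\begin{proof}
Lift the arcs that the two paths defining $\xi$ and $\xi'$ make in $T_k$ to the horoball described in Section \ref{special}, and apply the similarity $z\mapsto2^{1-k}z-1$. As $k\to\infty$, both arcs converge to the geodesic $I$ from $-1$ to $1$. The longitude becomes $z\mapsto z+2^{1-k}i$, and the lifts of $T_k\cap N'$ become slabs that exhaust $\HH^3$.

Lift $\Phi$ to a map $\Phi_k$ from the $k$th slab to $\HH^3$, taking the arc for $\xi'$ into the lifted path from $o$ to $\xi'$. It takes the other arc into a translate, by some $\gamma_k\in\Gamma$, of the lifted path from $o$ to $\xi$. It conjugates the longitude to an element $g_k\in\Gamma$. The $\Phi_k$ are local homeomorphisms that change lengths by factors tending to $1$. Hence there are isometries $\psi_k$ such that $\psi_k\Phi_k$ converges to the identity on compact sets.

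By Lemma \ref{tree} the rays stay a bounded distance from the paths. So $\psi_k\tilde\sigma_{\xi'}$ and $\psi_k\gamma_k\tilde\sigma_\xi$ both converge to $I$. Let $\tau_k'$ and $\tau_k$ be the times at which they pass closest to the top $(0,1)$ of $I$. At these times the two rays are close together in $M$, and their functions $\Delta$ are uniformly bounded. Passing to a subsequence, we may suppose that $\tau_k'-\tau_k\to a$, with $|a|\le C$.

Given $u\in\RR$, choose integers $j_k$ with $2^{1-k}j_k\to u$. Then $\psi_kg_k^{j_k}\psi_k^{-1}$ converges to $z\mapsto z+iu$. Put
\[
b_k=b_\xi\circ(g_k^{j_k}\gamma_k)^{-1},\qquad
\beta_\zeta(z,r)=\log\frac{|z-\zeta|^2+r^2}{2r}.
\]
We have the following convergence of Busemann functions:
\[
b_k\circ\psi_k^{-1}+\tau_k\to\beta_{1+iu},\qquad
b_{\xi'}\circ\psi_k^{-1}+\tau_k'\to\beta_1 .
\]
The difference of two Busemann functions extends continuously to the boundary away from their centers. Evaluating at $\psi_k(o)$, which tends to $-1$, gives
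\[
b_k(o)\to a+\log(1+u^2/4).
\]
The ray from $o$ to the center of $b_k$ passes a bounded distance from $\tilde\sigma_{\xi'}(\tau_k')$, so these centers converge to $\xi'$. Thus $b_k\to b_{\xi'}+a+\log(1+u^2/4)$. As $u$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{horo}]
If $\Gamma$ is elementary, then $\mathcal E$ itself has dimension at most $3$. Otherwise, a horosphere centered in $\Lambda\setminus\Lnh$ is dense in $\mathcal E$ \cite{Eberlein,DalBo}. If $b$ is centered in $\Lnh$, then it is bounded below on $\Gamma o$. Every function in $\overline{\Gamma b}$ satisfies the same bound and is centered in $\Lambda$. Thus $\overline{\Gamma b}\subset\Lnh\times\RR$, and the closure of the horosphere has dimension at most $3+\dim\Lnh\le4$.

Let $0<s\le1$, and take the manifold of Proposition \ref{example}. We have shown that $\dim K=\dim\Lnh=s$. For $\xi\in K$, Lemma \ref{closure} gives
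\[
K\times[C,\infty)\subset\overline{\Gamma b_\xi}\subset\Lnh\times\RR .
\]
The closure of the corresponding horosphere therefore has dimension exactly $3+s$.
\end{proof}

\end{document}
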